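\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[height=9in,width=6.5in]{geometry}
\usepackage{enumitem}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\re}{\mathbf{e}}
\newcommand{\Past}{\mathsf{Past}}
\newcommand{\notion}[1]{{\bf\textit{#1}}}

\begin{document}
\title{Uniform Eulerian Circuits Are Brownian\\ in Three and More Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Replace each edge of the $d$-dimensional discrete torus of side $N$ by two opposite directed edges, and choose an Eulerian circuit uniformly at random. We prove that for $d\ge3$, on every time scale $1\ll n\ll N^2$, the circuit converges to Brownian motion with the diffusion constant of simple random walk. So does its infinite-volume limit. This establishes Flory's ideality hypothesis for a fully packed polymer model in three dimensions. It also shows that the stationary rotor walk with independent, uniformly random cyclic orders is diffusive. The conclusion fails for $d\le2$. The proof is not perturbative: it combines the BEST theorem with an operation that exchanges the futures of two paths at a common vertex.
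\end{abstract}

\section{Introduction}\label{sec:intro}

Regard $\Z^d$ and the torus $(\Z/N\Z)^d$ as digraphs, with one edge in each direction between neighboring vertices. An \notion{Eulerian circuit} of the torus is a closed path that uses every directed edge exactly once. Choose such a circuit uniformly, start it at a uniformly random edge, and let $X^N_s\in\Z^d$ be the sum of its first $s$ steps. Equivalently, $X^N$ is simple random walk conditioned to use every directed edge of the torus exactly once in its first $2dN^d$ steps.

Eulerian circuits are counted by the BEST theorem \cite{BE,TS}. Its proof encodes a circuit by its tree of last-exit edges and an ordering of the other edges leaving each vertex. Hu, Lyons, and Tang \cite{HLT} used this encoding to prove the reverse Aldous--Broder algorithm. They also used it to reprove the original algorithm \cite{Aldous,Broder}, starting from the fact that a random walk conditioned on its transition counts is a uniform Eulerian path. In this way the law of the last-exit tree of the conditioned walk is known exactly, and Eulerian circuits can be sampled efficiently \cite{KMUW,Anari}. The encoding does not tell us what the path itself looks like.

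That question has arisen in several forms. Aldous and Yu \cite{AY} proposed the study of $X^N$ and made conjectures about its excursions. In the encoding above, $X^N$ is a rotor walk in its stationary state, with a random cyclic order at each vertex. Rotor walks were introduced as ``Eulerian walkers'' by Priezzhev, Dhar, Dhar, and Krishnamurthy \cite{PDDK}, who expected diffusive behavior when $d\ge3$. Finally, an Eulerian circuit is a Hamiltonian cycle of the line digraph, and hence a self-avoiding polymer that fills a periodic lattice, as in the planar model of Kasteleyn \cite{Kasteleyn}. Flory's ideality hypothesis \cite{Flory} predicts that in three dimensions the subchains of such a dense polymer have the large-scale statistics of ordinary random walk. We prove that this is so.

\begin{theorem}\label{thm:main}
Let $d\ge3$, and let $B$ be standard Brownian motion in $\R^d$.
\begin{enumerate}[label=(\roman*)]
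\item As $N\to\infty$, the path $X^N$ converges in law to a path $X$ in $\Z^d$ with stationary increments, and
\[
\bigl(\sqrt{d/n}\,X_{\lfloor nt\rfloor}\bigr)_{t\ge0}\Longrightarrow B\qquad\text{as } n\to\infty .
\]
\item If $n=n(N)\to\infty$ and $n/N^2\to0$, then $\bigl(\sqrt{d/n}\,X^N_{\lfloor nt\rfloor}\bigr)_{t\ge0}\Longrightarrow B$.
\end{enumerate}
In both cases the convergence is with respect to uniform convergence on compact time intervals.
\end{theorem}

\begin{remark}
The normalization is that of simple random walk, so the conditioning does not change the diffusion constant. The hypothesis $d\ge3$ is necessary; see Section \ref{sec:open}.
\end{remark}

We call $X$ the \notion{Eulerian walk} on $\Z^d$. To our knowledge, no central limit theorem for it was known in any dimension. The closest results concern other walks with memory. Chan \cite{Chan} proved transience, and bounded the mean number of visits by the Green function, for rotor walks started from the wired uniform spanning forest of a transient graph. Chan, Greco, Levine, and Li \cite{CGLL} proved an invariance principle for walks with local memory under a hypothesis that makes the walk a martingale, which $X$ is not. Diffusive behavior was proved for certain ``true'' self-avoiding walks in $d\ge3$ by Horv\'ath, T\'oth, and Vet\H{o} \cite{HTV}, and for the walk that traces the cycles of the interchange process, in $d\ge5$ and at large parameter, by Elboim and Sly \cite{ES}. The model here has no parameter to tune. Moreover, in three dimensions the past and future of a random walk meet at every scale, so we cannot hope to decouple them by showing that they stay apart.

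Here is the plan of the proof. We work in a large box, where the circuit is replaced by a family of paths from boundary to boundary, called strands. When two strands pass through one vertex, we may exchange their futures. This shows that the exit point of each strand has exactly the exit law of simple random walk. Thus the conditional mean of the exit point, given the past, is a martingale whose mean quadratic variation is known. The main task is to show that this martingale is close to the position of the path. By repeated exchanges, we replace the future of the given strand by the average future of many other strands, and a negative correlation inequality shows that this average is nearly deterministic. Every scaling limit is therefore a martingale. Its variance is at most that of Brownian motion, and a second exact computation shows that its Green function is also at most that of Brownian motion. The first bound prevents it from moving too fast and the second from moving too slowly, and together they identify it.

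A path may use up the edges around it, so the graph available to its future need not satisfy any ellipticity condition. We avoid this difficulty by making all our potential-theoretic estimates at record times, when the path faces an untouched half-space.

\section{Proof of the Main Theorem}\label{sec:proof}

Throughout, $d\ge3$, and $C$ denotes a finite constant depending only on $d$. The tail and head of an edge $e$ are written $e^-$ and $e^+$. For a column vector $v$, we write $v^{\otimes2}:=vv^{\mathsf T}$. Symmetric matrices are compared in the positive semidefinite order.

An \notion{open digraph} is a finite multi-digraph in which an edge may lack a tail or a head, and in which each vertex $x$ has the same number $\deg(x)\ge1$ of incoming and outgoing edges. An edge without a tail is a \notion{source}, and an edge without a head is a \notion{sink}. A finite set $\Lambda\subset\Z^d$ gives an open digraph whose edges are those with at least one endpoint in $\Lambda$. In that case $e^\pm$ continue to denote the endpoints in $\Z^d$, and we call $e$ \notion{interior} if both lie in $\Lambda$.

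A \notion{routing} is a choice, at each vertex, of a bijection from the incoming edges to the outgoing edges. We write $Se$ for the successor of $e$, and put $Se:=e$ when $e$ is a sink. A routing is \notion{acyclic} if iterating $S$ always leads to a sink. It then divides the edges into paths from sources to sinks, which we call \notion{strands}. We consider only open digraphs that have an acyclic routing, and we always choose that routing uniformly.

The \notion{random walk} on an open digraph leaves each vertex by a uniformly chosen edge and stops when it takes a sink. Let $\Delta(x,y)$ be $\deg(x)\mathbf 1_{\{x=y\}}$ minus the number of edges from $x$ to $y$, and let $g:=\Delta^{-1}$. Then $g(v,x)$ is the expected number of times the walk from $v$ uses a given edge leaving $x$. Attaching all sources and sinks to one new vertex, we see from the BEST theorem and the matrix-tree theorem that the number of acyclic routings is
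\begin{equation}\label{eq:best}
\det\Delta\,\prod_x\bigl(\deg(x)-1\bigr)!\,.
\end{equation}

In Section \ref{sec:mainlemma}, we state the main lemma (Lemma \ref{lem:main}) and two auxiliary lemmas, and deduce Theorem \ref{thm:main} from them. Section \ref{sec:exact} establishes the exact identities behind the auxiliary lemmas. Section \ref{sec:records} contains the estimate at record times, and Section \ref{sec:mainproof} proves the main lemma.

\subsection{The Main Lemma and its Consequences}\label{sec:mainlemma}

Let $\Lambda:=[-R,R]^d\cap\Z^d$. For an edge $e$, let $W(e)\in\Z^d$ be the head of the last edge of its strand. Let $\Past(e)$ be the part of the strand from its source up to and including $e$, and set
\[
M(e):=\E\bigl[W(e)\bigm|\Past(e)\bigr].
\]
Let $\re$ be uniform among the edges with head in $\Lambda$, independently of the routing, and put $\widetilde X_s:=(S^s\re)^+-\re^+$. An edge that is not a sink has at most one preimage under $S^s$. Hence, if $F\ge0$ is a function of an edge and the routing that vanishes on sinks, then
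\begin{equation}\label{eq:shift}
\E F(S^s\re)\le\E F(\re).
\end{equation}

\begin{lemma}\label{lem:main}
The following hold as $R\to\infty$.
\begin{enumerate}[label=(\roman*)]
\item $\E\,|M(\re)-\re^+|^2=o(R^2)$.
\item If $n=n(R)$ and $r=r(R)$ are positive integers with $\liminf r/R>0$, then
\[
\P\Bigl[\max_{s\le n}|\widetilde X_s|_\infty\ge2r\Bigr]\le\frac4r\,\E\Bigl(|\widetilde X_n|-\frac r4\Bigr)_++o(1).
\]
\end{enumerate}
\end{lemma}

The first auxiliary lemma gives two bounds with sharp constants. The second says that the law of a strand depends little on distant parts of the digraph.

\begin{lemma}\label{lem:sharp}
\begin{enumerate}[label=(\roman*)]
\item The sequence $\bigl(M(S^s\re)\bigr)_{s\ge0}$ is a martingale, and each of its increments has covariance at most $I/d$.
\item If $e$ is interior and $f\ne e$, then the probability that $f$ comes after $e$ on the same strand is at most the expected number of traversals of $f$ by simple random walk on $\Z^d$ started at $e^+$.
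\end{enumerate}
\end{lemma}

\begin{lemma}\label{lem:local}
Let $1\le r\le\rho$. Suppose that two open digraphs both agree with $\Z^d$ on the Euclidean ball of radius $\rho$ about $e^+$. In each, follow the strand from $e$ until it first leaves the ball of radius $r$. The laws of the two resulting paths are within $C\sqrt{r/\rho}$ in total variation.
\end{lemma}

To identify the limit, we use the following characterization of Brownian motion. For a positive semidefinite matrix $\theta$, let
\[
\Psi(\theta):=\int_0^\infty\det(I+s\theta)^{-1/2}\,ds=\int_0^\infty\E\,e^{-|\theta^{1/2}B_s|^2/2}\,ds .
\]
Since $d\ge3$, we have $\Psi(I)<\infty$. Where it is finite, $\Psi$ is strictly convex and strictly decreasing.

\begin{lemma}\label{lem:char}
Let $Z$ be a c\`adl\`ag martingale in $\R^d$ with $Z_0=0$ and stationary increments. Suppose that $\E Z_t^{\otimes2}\le tI$ for all $t$, and that
\begin{equation}\label{eq:green}
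\int_0^\infty\E\,e^{-|Z_t|^2/(2\varepsilon)}\,dt\le\varepsilon\Psi(I)\qquad\text{for all }\varepsilon>0 .
\end{equation}
Then $Z$ is standard Brownian motion.
\end{lemma}

\begin{proof}
Let $[Z]$ be the matrix quadratic variation of $Z$. For Lebesgue-a.e.\ $t>0$, it a.s.\ has a derivative $\theta_t$ at $t$, and $\E\theta_t\le I$. Fix such a $t$. Being a left derivative, $\theta_t$ is determined by the past at time $t$.

The martingales $Z^\varepsilon_s:=(Z_{t+\varepsilon s}-Z_t)/\sqrt\varepsilon$ satisfy $[Z^\varepsilon]_s\to s\theta_t$ a.s.\ as $\varepsilon\to0$. Their largest jump on a compact interval therefore tends to $0$ a.s. It is bounded in $L^2$, so it also tends to $0$ in $L^1$. Pass to a subsequence along which the last convergence holds conditionally on the past at time $t$. The martingale central limit theorem \cite[Theorem 7.1.4(a)]{EK}, applied conditionally, gives
\[
\E\,e^{-|Z^\varepsilon_s|^2/2}\to\E\det(I+s\theta_t)^{-1/2}.
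\]
By stationarity, \eqref{eq:green}, and Fatou's lemma, $\E\Psi(\theta_t)\le\Psi(I)$. On the other hand, $\E\Psi(\theta_t)\ge\Psi(\E\theta_t)\ge\Psi(I)$. Equality forces $\theta_t=I$ a.s.

It follows that $[Z]_t-tI$ is positive semidefinite for every $t$. Its mean is at most $0$, so it vanishes. Thus $Z$ is continuous, and L\'evy's theorem applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Deleting one vertex of the torus leaves an open digraph, and each of its acyclic routings extends to exactly $(2d-1)!$ Eulerian circuits. So Lemma \ref{lem:local} applies to tori as well as to boxes. It shows that $X^N$ converges in law to a path $X$, which is also the limit of the strands of large boxes. The increments of $X$ are stationary because those of $X^N$ are.

Put $Z^n_t:=\sqrt{d/n}\,X_{\lfloor nt\rfloor}$. Fix $A\ge1$, take $R:=\lceil A\sqrt n\rceil$, and define $\widetilde Z^n$ in the same way from $\widetilde X$. By \eqref{eq:shift} and Lemmas \ref{lem:main}(i) and \ref{lem:sharp}(i), there are martingales $M^n$ with $M^n_0=0$ such that
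\begin{equation}\label{eq:approx}
\sup_t\E|\widetilde Z^n_t-M^n_t|^2\to0\qquad\text{and}\qquad\E(M^n_t-M^n_s)^{\otimes2}\le(t-s+1/n)\,I\quad(s\le t).
\end{equation}

We next compare $Z^n$ with $\widetilde Z^n$ on an interval $[0,T]$. Let $r:=\lceil\sqrt{An}\rceil$. By Lemma \ref{lem:main}(ii) and \eqref{eq:approx}, the probability that $|\widetilde X|_\infty$ reaches $2r$ by time $Tn$ is at most $CT/A+o(1)$. The probability that $\re$ is within distance $\rho:=A^{3/4}\sqrt n$ of the boundary of $\Lambda$ is at most $CA^{-1/4}$. Lemma \ref{lem:local} now gives
\begin{equation}\label{eq:tv}
\limsup_{n\to\infty}\,d_{\mathrm{TV}}\bigl((Z^n_t)_{t\le T},\,(\widetilde Z^n_t)_{t\le T}\bigr)\le C(1+T)A^{-1/8}.
\end{equation}

Let $A$ tend to infinity slowly with $n$. Then \eqref{eq:approx} and \eqref{eq:tv} show that every subsequence of $(Z^n)$ has a further subsequence whose finite-dimensional distributions converge to those of a martingale $Z$ with $\E Z_t^{\otimes2}\le tI$. This martingale has stationary increments and is continuous in $L^2$, so it has a c\`adl\`ag version. Lemma \ref{lem:sharp}(ii) passes to the limit and shows that the expected number of visits of $X$ to any vertex is at most that of simple random walk. The local central limit theorem for simple random walk and Fatou's lemma then give \eqref{eq:green}. By Lemma \ref{lem:char}, the finite-dimensional distributions of $Z^n$ converge to those of $B$.

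For tightness, fix $\varepsilon,\delta>0$ and apply Lemma \ref{lem:main}(ii) up to time $\lfloor\delta n\rfloor$, with $r:=\lfloor4\varepsilon\sqrt{n/d}\rfloor$. Let $n\to\infty$ and then $A\to\infty$. Using \eqref{eq:tv} and the $L^2$ bound in \eqref{eq:approx}, we obtain
\[
\limsup_{n\to\infty}\P\Bigl[\sup_{t\le\delta}|Z^n_t|_\infty\ge8\varepsilon\Bigr]\le\frac1\varepsilon\,\E\bigl(|B_\delta|-\varepsilon\bigr)_+ .
\]
The right-hand side is $o(\delta)$ as $\delta\to0$. Since the increments of $X$ are stationary, this gives tightness and proves (i).

Finally, suppose that $n=o(N^2)$. By (i), with probability tending to one, $X$ stays within distance $o(N)$ of the origin up to time $Tn$. By Lemma \ref{lem:local} with $\rho=N/3$, the total variation distance between $X^N$ and $X$ up to that time tends to $0$. This proves (ii).
\end{proof}

\subsection{Switching, Merging, and Cutting}\label{sec:exact}

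Suppose that $e$ and $e'$ have the same head and lie on different strands. To \notion{switch} them is to exchange their successors. The result is again an acyclic routing in which $e$ and $e'$ lie on different strands, so switching is a measure-preserving involution of this event.

Given a function $a$ on the sinks, its \notion{harmonic extension} is the unique function $w$ on the vertices such that $\deg(x)w(x)=\sum_{f^-=x}w(f^+)$, where $w(f^+)$ means $a(f)$ if $f$ is a sink. The next lemma is closely related to known identities for rotor walks \cite{HLMPPW,Chan}.

\begin{lemma}\label{lem:exit}
Consider any open digraph.
\begin{enumerate}[label=(\roman*)]
\item Let $A(e)$ be the value of $a$ at the last edge of the strand through $e$. Then $\E A(e)=w(e^+)$.
\item If $\sigma$ is a source with a head and $f$ has a tail, then $f$ lies on the strand of $\sigma$ with probability $g(\sigma^+,f^-)$. In particular, $\sum_\sigma g(\sigma^+,x)=1$ for every vertex $x$.
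\end{enumerate}
\end{lemma}

\begin{proof}
Let $e$ and $e'$ have head $x$. If they lie on the same strand, then $A(e)=A(e')$. Otherwise, switching exchanges these two values. Hence $\E A(e)$ depends only on $x$. The sum of $A$ over the edges entering $x$ equals its sum over the edges leaving $x$, so this function of $x$ is harmonic. This proves (i).

Apply (i) to the reversed digraph. It shows that $f$ lies on the strand of $\sigma$ with the probability that the reversed walk from $f^-$ ends by taking $\sigma$. A path from $\sigma$ to $f$ has the same weight $\prod1/\deg$ for the forward and reversed walks, which gives (ii).
\end{proof}

Conditioning on $Se=f$ amounts to \notion{merging} $e$ and $f$ into one edge and deleting any vertex left without edges. The conditional law is uniform on the acyclic routings of the merged digraph.

We often \notion{explore} the strand of a source, called the \notion{tagged} source, by revealing one successor at a time. At each stage, the revealed path is a source of the merged digraph, and we call its head the \notion{tip}. Suppose that one step moves the tip from $x$ to $y$. Let $w$ and $w'$ be the harmonic extensions of $a$ before and after the step, and let $g'$ be the new Green function. Put $\nabla:=w(y)-w(x)$ and $k:=g'(\cdot,x)$. The step changes only the equation at $x$, from which it removes the term $w(x)-w(y)$. Therefore
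\begin{equation}\label{eq:update}
w'-w=-\nabla\,k\qquad\text{and}\qquad w'(y)-w(x)=\nabla\,\bigl(1-k(y)\bigr).
\end{equation}
If the step takes a sink, we read $k(y)$ as $0$ and both $w(y)$ and $w'(y)$ as the value of $a$ on that sink. If $x$ is deleted, then $\nabla=0$ and we put $k:=0$. By Lemma \ref{lem:exit}(ii), $0\le k(y)\le1$.

By Lemma \ref{lem:exit}(i), the second quantity in \eqref{eq:update} is the increment of the conditional mean of $A$ for the tagged source. For any other source $\sigma$, the corresponding increment is $-\nabla k(\sigma^+)$. These two increments have opposite signs. Summing their products over the exploration, we obtain
\begin{equation}\label{eq:negcorr}
\operatorname{Cov}\bigl(A(\sigma),A(\sigma')\bigr)\le0\qquad\text{for distinct sources }\sigma,\sigma' .
\end{equation}
This is an analogue of Liggett's correlation inequality for the symmetric exclusion process \cite{Liggett}.

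To \notion{cut} an interior edge $e$ is to replace it by a source $\hat e$ with head $e^+$ and a sink $\check e$ with tail $e^-$. The original law is the law after cutting, conditioned on the event that the strand of $\hat e$ does not end at $\check e$. By Lemma \ref{lem:exit}(i), this event has the probability $p_e$ that the walk from $e^+$ takes another sink before $\check e$. Since $\Z^d$ is transient, $p_e\ge1/C$. Thus, if we cut one or two edges of a box and write $\P^{\mathrm{cut}}$ for the resulting law, then
\begin{equation}\label{eq:cut}
\P=\P^{\mathrm{cut}}[\,\cdot\mid D\,]\quad\text{for an event $D$ with }\P^{\mathrm{cut}}[D]\ge1/C .
\end{equation}

\begin{proof}[Proof of Lemma \ref{lem:sharp}]
The martingale property in (i) is clear, because $\Past(S^s\re)$ increases with $s$. Along the strand of a source $\sigma$, the martingale $M$ runs from $\sigma^+$ to $W(\sigma)$. By Lemma \ref{lem:exit}(i), $W(\sigma)$ has the exit law of simple random walk. Hence the expected sum of $\bigl(M(Se)-M(e)\bigr)^{\otimes2}$ along this strand is
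\[
\operatorname{Cov}W(\sigma)=\sum_{f\colon f^-\in\Lambda}g(\sigma^+,f^-)\,(f^+-f^-)^{\otimes2}.
\]
By Lemma \ref{lem:exit}(ii), the sum of this over $\sigma$ is $2|\Lambda|I$. There are $2d|\Lambda|$ choices of $\re$, so (i) follows from \eqref{eq:shift}.

For (ii), cut $e$. By Lemma \ref{lem:exit}(ii), the probability in question is at most $g^{\mathrm{cut}}(e^+,f^-)/p_e$. The walk from $e^+$ in the uncut box consists of independent runs of the walk in the cut box, and their number is geometric with mean $1/p_e$. So this ratio is the expected number of traversals of $f$ before the walk leaves $\Lambda$.
\end{proof}

For the rest of the paper, write $Y(e):=\bigl(W(e)-e^+\bigr)_1/R$, where the subscript denotes the first coordinate. Note that $|Y|\le3$.

\begin{lemma}\label{lem:two}
For interior edges $e$ and $f$, with $\ell:=1+|e^+-f^+|$, we have $\E\bigl[Y(e)Y(f)\bigr]\le C\ell^{2-d}+C\ell/R$.
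\end{lemma}

\begin{proof}
We may assume that $e\ne f$. Cut both edges, and give every sink $\sigma$, including $\check e$ and $\check f$, the value $a(\sigma):=(\sigma^+-e^+)_1/R$, where $\sigma^+$ is the head in $\Z^d$. The harmonic extension is linear, so $\E^{\mathrm{cut}}A(\hat e)=0$. By \eqref{eq:negcorr}, $\E^{\mathrm{cut}}\bigl[A(\hat e)A(\hat f)\bigr]\le0$.

This product is $O(\ell/R)$ unless both strands reach the boundary of $\Lambda$. The routings in which both do so are exactly the acyclic routings of the uncut box in which $e$ and $f$ lie on different strands. On that event, the product equals $Y(e)Y(f)+O(\ell/R)$. By \eqref{eq:cut}, that event therefore contributes at most $C\ell/R$ to $\E[Y(e)Y(f)]$. By Lemma \ref{lem:sharp}(ii), $e$ and $f$ lie on the same strand with probability at most $C\ell^{2-d}$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:local}]
Take $e^+$ as the origin, and let $K$ and $U$ be the balls of radii $r+1$ and $\rho$. We may assume that $\eta:=\sqrt{r/\rho}$ is small. Let $\gamma$ be a path that starts with $e$ and has all its vertices in $K$. Mark with a superscript $\gamma$ the objects obtained by merging its edges. By \eqref{eq:best}, the probability that the strand follows $\gamma$ is $c(\gamma)\det\Delta^\gamma/\det\Delta$, where $c(\gamma)$ depends only on $\gamma$. It vanishes exactly when some vertex of the merged digraph cannot reach the complement of $K$. This condition also depends only on $\gamma$, so we may assume that the probability is positive.

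Let $V$ be the vertex set. For edges $z,z'$ leaving $U$, let $T(z,z')$ be the probability that the walk, after taking $z$, hits $K$ and then first leaves $U$ by $z'$. Write $\Delta_J$ for the principal submatrix on $J$. Then
\begin{equation}\label{eq:loops}
\frac{\det\Delta_V\,\det\Delta_{U\setminus K}}{\det\Delta_U\,\det\Delta_{V\setminus K}}=\det(I-T).
\end{equation}
Indeed, minus the logarithm of either side is the mass, under the random walk loop measure \cite[Chapter 9]{LL}, of the loops that meet both $K$ and $V\setminus U$. The same identity holds after merging, and merging does not change the rows outside $K$. So it suffices to show that $\det(I-T^\gamma)=\bigl(1+O(\eta)\bigr)\det(I-T)$. The probability of $\gamma$ is then $1+O(\eta)$ times its probability in the open digraph $U$.

Fix $z'$. Let $h_0(v)$ and $h(v)$ be the probabilities that the walk from $v$ first leaves $U$ by $z'$, before and after merging, and put $\pi(z'):=h_0(0)$. The Harnack and difference estimates \cite[Section 6.3]{LL} give $h_0(v)=\bigl(1+O(|v|/\rho)\bigr)\pi(z')$ for $|v|\le\rho/2$. Let $m:=\max_K|h-\pi(z')|$. From distance about $\sqrt{r\rho}$, the walk hits $K$ before leaving $U$ with probability $O(\eta^{d-2})$, and until it does so the two walks agree. At that distance, therefore, $|h-\pi(z')|\le C\eta\,\pi(z')+C\eta\,m$. By the maximum principle, $m$ obeys the same bound, whence $m\le C\eta\,\pi(z')$.

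Let $q(z)$ be the probability of hitting $K$ after taking $z$; it does not depend on $\gamma$. Regard $q$ as a column and $\pi$ as a row. We have shown that $T^\gamma=q\pi+E$, where $E\mathbf1=0$ and $|E(z,z')|\le C\eta\,\pi(z')$. These bounds imply that $|\operatorname{tr}E^j|\le(C\eta)^j$ and that $|\pi E^j|\le(C\eta)^j\pi$ entrywise. Since $\pi(I-E)^{-1}\mathbf1=1$, we get
\[
\det(I-T^\gamma)=\det(I-E)\cdot\pi(I-E)^{-1}(\mathbf1-q)=\bigl(1+O(\eta)\bigr)\,\pi(\mathbf1-q).
\]
The same computation applies to $T$, which completes the proof.
\end{proof}

\subsection{Record Times}\label{sec:records}

Let $H_h:=\{x\in\Z^d:x_1\ge h\}$. For a half-space $H$ of this form, let $\cE_H(\varphi)$ be the sum of $\bigl(\varphi(v)-\varphi(v')\bigr)^2$ over unordered pairs of neighbors in $H$. Let $\cE_H^{v,L}(\varphi)$ be the same sum over the pairs within graph distance $L$ of $v$. A half-space is transient, so it carries a unit flow of finite energy from a boundary vertex to infinity \cite[Chapter 2]{LP}. Translate this flow to start at $v$, split it at distance $L$, and apply the Cauchy--Schwarz inequality. For every finitely supported $\varphi$ and every $v\in H$, we obtain
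\begin{equation}\label{eq:flow}
|\varphi(v)|\le C\,\cE_H^{v,L}(\varphi)^{1/2}+\varepsilon_L\,\cE_H(\varphi)^{1/2},\qquad\text{where }\varepsilon_L\to0\text{ as }L\to\infty .
\end{equation}
In particular, $\varphi(v)^2\le C\cE_H(\varphi)$.

The next lemma says that when the tip reaches a new level, the harmonic function at the tip has typically been changed very little by the exploration.

\begin{lemma}\label{lem:record}
In a box $\Lambda$, cut an edge $e$ and at most one other edge. Take $e^+$ as the origin, and suppose that the endpoints of the cut edges have sup norm less than $r$. Let $a$ be a function on the sinks with $|a|\le1$. Explore the strand of $\hat e$, and let $x_t$ and $w_t$ be the tip and the harmonic extension of $a$ after $t$ steps. Let $\tau_h$ be the first time that $x_t\in H_h\cap\Lambda$. Then
\[
\frac1r\sum_{h=r}^{2r-1}\E^{\mathrm{cut}}\Bigl[\bigl(w_{\tau_h}(x_{\tau_h})-w_0(x_{\tau_h})\bigr)^2;\ \tau_h<\infty\Bigr]\le\delta(r),
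\]
where $\delta(r)$ depends only on $d$ and $r$ and tends to $0$ as $r\to\infty$. The same holds for each of the $2d$ coordinate directions.
\end{lemma}

\begin{proof}
Consider one step of the exploration, from $x$ to $y$, with the notation of \eqref{eq:update}. Let $H=H_h$, where $h\ge r$ and the tips up to and including $x$ lie outside $H$. No edge with both endpoints in $H$ has been cut or merged. Extend Green functions by $0$ outside $\Lambda$, and put $c':=1-k(y)$. We claim that
\begin{equation}\label{eq:claim}
\cE_H(k)\le Cc'^2 .
\end{equation}
We prove this in three steps, all in the merged digraph after the move.

First, we record an energy identity. Let $\varphi=g'(\cdot,z)$ for a vertex $z$, and let $\Phi$ be convex and differentiable with $\Phi(0)=0$. Multiply the equation $\Delta'\varphi=\mathbf1_z$ by $\Phi'(\varphi)$ and sum over the vertices. Since in-degrees equal out-degrees,
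\begin{equation}\label{eq:bregman}
\Phi'\bigl(\varphi(z)\bigr)=\sum_{\sigma}\Phi\bigl(\varphi(\sigma^+)\bigr)+\sum_{f}\Bigl[\Phi\bigl(\varphi(f^+)\bigr)-\Phi\bigl(\varphi(f^-)\bigr)-\Phi'\bigl(\varphi(f^-)\bigr)\bigl(\varphi(f^+)-\varphi(f^-)\bigr)\Bigr].
\end{equation}
Here $\sigma$ ranges over the sources and $f$ over the other edges, and $\varphi$ is $0$ at the head of a sink. Each bracket is nonnegative. The choice $\Phi(t)=t^2/2$ gives $\cE_H(\varphi)\le2\varphi(z)$. Together with \eqref{eq:flow}, this shows that
\begin{equation}\label{eq:diag}
g'(z,z)\le C\qquad(z\in H\cap\Lambda).
\end{equation}

Second, we show that a vertex of $H$ is not reserved for the tagged strand. Let $\psi(v):=g'(y,v)$, with $\psi:=0$ if the step took a sink. By Lemma \ref{lem:exit}(ii), $0\le\psi\le1$. Moreover, $\psi(v)$ is the average of $\psi(f^-)$ over the edges $f$ entering $v$, where the tagged source is given the value $1$ and the other sources the value $0$. Hence
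\[
\sum_{f^+=v}\bigl(\psi(f^-)-\psi(v)\bigr)^2=\sum_{f^+=v}\psi(f^-)^2-\deg(v)\psi(v)^2 .
\]
When we sum over $v$, the right-hand side telescopes to at most $1$, so $\cE_H(\psi)\le1$. The averaging property also gives $1-\psi(v')\le2d\bigl(1-\psi(v)\bigr)$ for neighbors $v,v'\in H$. Fix $L$ with $\varepsilon_L\le1/2$. Then $\cE_H^{v,L}(\psi)^{1/2}\le C\bigl(1-\psi(v)\bigr)$, and \eqref{eq:flow} yields $\psi(v)\le C\bigl(1-\psi(v)\bigr)+1/2$. Thus
\begin{equation}\label{eq:free}
1-\psi(v)\ge1/C\qquad(v\in H).
\end{equation}

Third, let $v\in H\cap\Lambda$. The walk from a vertex $s$ hits $v$ with probability $g'(s,v)/g'(v,v)$, so $k(s)\ge g'(s,v)k(v)/g'(v,v)$. Sum this over the heads $s$ of the untagged sources and use Lemma \ref{lem:exit}(ii). We get
\[
c'\ge\bigl(1-\psi(v)\bigr)\,k(v)/g'(v,v).
\]
By \eqref{eq:diag} and \eqref{eq:free}, $\lambda:=\max_Hk\le Cc'$. Now apply \eqref{eq:bregman} to $\varphi=k$, with $\Phi'(t)=\min(t,\lambda)$. For every edge inside $H$, the bracket is half the squared gradient of $k$. The tagged source contributes $\Phi(k(y))\ge\lambda k(y)-\lambda^2/2$. Hence $\cE_H(k)\le2\lambda c'+\lambda^2$, which proves \eqref{eq:claim}.

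Let $m_t$ be the conditional mean of $A(\hat e)$ after $t$ steps. By \eqref{eq:update} and \eqref{eq:claim},
\begin{equation}\label{eq:increment}
\cE_{H_h}(w_{t+1}-w_t)\le C(m_{t+1}-m_t)^2\qquad\text{for }h\ge r\text{ and }t<\tau_h .
\end{equation}
The right-hand side, summed over $t$, has expectation at most $C$.

Let $\varphi_h$ be $w_t-w_0$ evaluated at time $\tau_h$, or at the end of the exploration if $\tau_h=\infty$, and extended by $0$ outside $\Lambda$. For $v\in H_h\cap\Lambda$, the value $w_t(v)$ is a martingale up to that time. Indeed, no edge leaving $v$ has been merged, and $w_t(v)$ is the conditional mean of the average of $A$ over these edges. Martingale increments are orthogonal, so \eqref{eq:increment} gives $\E^{\mathrm{cut}}\cE_{H_h}(\varphi_h)\le C$.

Let $\cE^h$ denote the energy of the slab $\{h\le x_1\le h+L\}$. Each pair of neighbors lies in at most $L+1$ such slabs. At each time $t$, apply \eqref{eq:increment} with the smallest $h\ge r$ for which $t<\tau_h$. Orthogonality now gives
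\[
\sum_{h\ge r}\E^{\mathrm{cut}}\cE^h(\varphi_h)\le C(L+1).
\]
Finally, apply \eqref{eq:flow} to $\varphi_h$ at $v=x_{\tau_h}$, which lies at level $h$. The average in the statement is at most $C(L+1)/r+C\varepsilon_L^2$. Taking $L=\lfloor\sqrt r\rfloor$ completes the proof.
\end{proof}

The first application is that a strand that has traveled far is unlikely to come back.

\begin{lemma}\label{lem:return}
Fix $\ell$.
\begin{enumerate}[label=(\roman*)]
\item The probability that $f=S^je$ for some $j\ge k$ tends to $0$ as $k\to\infty$, uniformly over $R$ and over distinct interior edges with $|e^+-f^+|\le\ell$.
\item Let $D_k$ be the event that, for some edge $e'$ with $|e'^+-\re^+|\le\ell$, the head of $S^ke'$ is within distance $\ell$ of $\re^+$ or is the head of an edge of $\Past(\re)$. Then $\lim_{k\to\infty}\limsup_{R\to\infty}\P[D_k]=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Cut $e$ and $f$, and let $a$ be the indicator of $\check f$. No edge is used twice. Hence there are radii $r=r(k)\to\infty$ such that a strand from $\hat e$ with at least $k$ steps leaves the cube of radius $2r$ about $e^+$. If it then ends at $\check f$, there is a coordinate direction for which $\tau_h<\infty$ for all $h\in[r,2r)$. The probability that $\tau_h<\infty$ and the strand ends at $\check f$ is $\E^{\mathrm{cut}}\bigl[w_{\tau_h}(x_{\tau_h});\tau_h<\infty\bigr]$. For large $r$, we have $w_0\le Cr^{2-d}$ on $H_r$. Averaging over $h$ and using Lemma \ref{lem:record} and \eqref{eq:cut}, we bound the probability in (i) by $C\bigl(\delta(r)^{1/2}+r^{2-d}\bigr)$.

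(ii) There are boundedly many choices for the position of $e'$ relative to $\re$, so fix one. Since $R\to\infty$ first, we may assume that $\re$ is far from the boundary. The event that $S^ke'$ ends within distance $\ell$ of $\re^+$ is handled by (i). In the remaining case, $S^ke'$ has the same head as some edge $b\in\Past(\re)$ with $b\ne\re$.

Suppose first that $e'$ and $\re$ lie on different strands, and switch $S^ke'$ with $b$. In the new routing, $\re=S^je'$ for some $j>k$. The edge $S^ke'$ is unchanged, so this map of routings is at most $2d$-to-one. Thus (i) applies.

Suppose instead that they lie on the same strand. Write $\re=S^je'$ and $b=S^ie'$, where $i<j$ and either index may be negative. If $j\ge k/2$, then (i) applies again. Otherwise, $S^ke'$ has the same head as an edge that precedes it on its strand by more than $k/2$ steps. By (i), the expected fraction of edges with this property tends to $0$ as $R\to\infty$ and then $k\to\infty$. Now use \eqref{eq:shift}.
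\end{proof}

\subsection{Proof of Lemma \ref{lem:main}}\label{sec:mainproof}

The proof of (i) combines local modifications with stationarity, in the spirit of the indistinguishability argument of Lyons and Schramm \cite{LS}.

\begin{proof}[Proof of Lemma \ref{lem:main}(i)]
Put $\chi(e):=\E[Y(e)\mid\Past(e)]$. By symmetry among the coordinates, it suffices to show that
\[
\E\,\chi(\re)^2=\E\bigl[\chi(\re)Y(\re)\bigr]\to0 .
\]
View the routing, with the bounded labels $\chi$ and $Y$ on its edges, from a uniformly random vertex of $\Lambda$. By compactness, we may assume that it converges in law, in the product topology, to a translation-invariant random routing of $\Z^d$ with labels $\chi$ and $Y$.

Consider the Hilbert space of translation-covariant functions $F(e)$ of an edge and this labeled routing, with inner product
\[
\langle F,F'\rangle:=\frac1{2d}\sum_{e^+=0}\E\bigl[F(e)F'(e)\bigr].
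\]
We must show that $\langle\chi,Y\rangle=0$. Let $\Pi$ be the orthogonal projection that averages over the edges with a common head, and let $(SF)(e):=F(Se)$. The successors of the edges entering $0$ are the edges leaving $0$, so translation invariance makes $S$ an isometry. By the mean ergodic theorem, the Ces\`aro averages of $S^k$ converge strongly to the orthogonal projection $P$ onto the $S$-invariant functions. By von Neumann's theorem on alternating projections \cite{vN}, $(\Pi P)^m$ converges strongly to the orthogonal projection $Q$ onto the functions fixed by both $\Pi$ and $S$.

We first show that $QY=0$. A function fixed by $\Pi$ and $S$ takes the same value on all edges of $\Z^d$. Thus $QY$ is a translation-invariant random variable. If $\overline Y_L$ is the average of $Y$ over the edges with head in $[-L,L]^d$, then $\|QY\|^2=\langle QY,Y\rangle=\E\bigl[(QY)\overline Y_L\bigr]$. Hence $\|QY\|^2\le\E\overline Y_L^2$, which tends to $0$ as $L\to\infty$ by Lemma \ref{lem:two}.

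It remains to show that
\begin{equation}\label{eq:walk}
\bigl\langle\chi,(\Pi P)^mY\bigr\rangle=\langle\chi,Y\rangle\qquad\text{for every }m .
\end{equation}
Fix positive integers $k_1,\dots,k_m$, and return to the finite box. Put $f_0:=\re$. For $1\le j\le m$, choose $f_j'$ uniformly among the edges with the same head as $f_{j-1}$, and put $f_j:=S^{k_j}f_j'$. Call the path from $f'_j$ to $f_j$ the $j$th \notion{leg}. With probability tending to one, no leg reaches the boundary, and
\[
\E\bigl[\chi(\re)Y(f_m)\bigr]\to\bigl\langle\chi,\Pi S^{k_1}\Pi S^{k_2}\cdots\Pi S^{k_m}Y\bigr\rangle\qquad\text{as }R\to\infty.
\]
Let $\cG_j$ be generated by $\Past(\re)$ and the first $j$ legs. Given $\cG_j$, the routing is uniform on the digraph in which these paths have been merged.

Say that leg $j\ge1$ is \notion{clean} if $f_j^+$ is not the head of an edge of $\Past(\re)$ or of an earlier leg. On this event, we claim that every edge $f'$ with head $f_j^+$ satisfies
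\begin{equation}\label{eq:same}
\E\bigl[W(f')\bigm|\cG_j\bigr]=\E\bigl[W(f_j)\bigm|\cG_j\bigr].
\end{equation}
If $f'$ belongs to leg $j$, then $W(f')=W(f_j)$. If it does not, then neither $f'$ nor $f_j$ has a revealed successor. They are then the final parts of two edges of the merged digraph with the same head, and Lemma \ref{lem:exit}(i) applies. For $j=0$, the same argument shows that \eqref{eq:same} always holds, with $\Past(\re)$ in the role of the leg.

Now $\chi(\re)$ is $\cG_0$-measurable, $W(f_{j+1})=W(f'_{j+1})$, and the heads of all the legs are within a bounded distance of $\re^+$. Therefore
\[
\Bigl|\E\bigl[\chi(\re)Y(f_m)\bigr]-\E\bigl[\chi(\re)Y(\re)\bigr]\Bigr|\le C\sum_{j=1}^{m-1}\P[\text{leg $j$ is not clean}]+o(1).
\]
The edge $f_j'$ and all earlier legs lie within distance $\ell:=k_1+\dots+k_{j-1}$ of $\re^+$. By Lemma \ref{lem:return}(ii), the $\limsup$ in $R$ of the $j$th summand tends to $0$ as $k_j\to\infty$ with $k_1,\dots,k_{j-1}$ fixed. Let $R\to\infty$, and then take Ces\`aro limits in $k_m,k_{m-1},\dots,k_1$, in this order. This gives \eqref{eq:walk}. Letting $m\to\infty$, we conclude that $\langle\chi,Y\rangle=\langle\chi,QY\rangle=0$.
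\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:main}(ii)]
With probability $1-o(1)$, the edge $\re$ is interior. Condition on $\re=e$, and take $e^+$ as the origin. Consider the martingale
\[
N_s:=\E\bigl[W(e)\bigm|e,Se,\dots,S^se\bigr].
\]
It is the conditional expectation of $M(S^se)$ given $e,\dots,S^se$. So part (i) and \eqref{eq:shift} show that $\E|N_n-\widetilde X_n|=o(R)$, after averaging over $e$.

Cut $e$, and give each sink $\sigma$ the vector value $\sigma^+$; in particular, $\check e$ has the value $0$. Then $w_0(v)=v$. Given the first $s$ steps of the strand of $\hat e$, the conditional mean of its final value is $N_s$ times the conditional probability that it does not end at $\check e$. Hence, along every path that has positive probability in the uncut box,
\begin{equation}\label{eq:compare}
|w_s(x_s)|\le|N_s| .
\end{equation}

Suppose that $\max_{s\le n}|\widetilde X_s|_\infty\ge2r$. For some coordinate direction, we then have $\tau_h\le n$ for all $h\in[r,2r)$. Apply Lemma \ref{lem:record} to that coordinate of the boundary values, divided by $3R$. By Markov's inequality and \eqref{eq:cut}, outside an event of probability at most $C\delta(r)R^2/r^2=o(1)$, there is such an $h$ for which that coordinate of $w_{\tau_h}(x_{\tau_h})-x_{\tau_h}$ has absolute value at most $r/2$. By \eqref{eq:compare}, $|N_{\tau_h}|\ge r/2$. Doob's inequality, applied to the submartingale $(|N_s|-r/4)_+$, gives
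\[
\P\Bigl[\max_{s\le n}|N_s|\ge\frac r2\Bigr]\le\frac4r\,\E\Bigl(|N_n|-\frac r4\Bigr)_+\le\frac4r\,\E\Bigl(|\widetilde X_n|-\frac r4\Bigr)_++o(1).
\]
This completes the proof.
\end{proof}

\section{Concluding Remarks}

\subsection{Last-Exit Trees and Rotor Walks}

The bijection behind the BEST theorem (see \cite{HLT}) gives the following construction of $X^N$. Sample a uniform spanning tree of the torus and direct it toward the origin. At each vertex, order the outgoing edges uniformly at random, subject to the tree edge, if there is one, coming last. Start at the origin and always leave by the first unused edge.

The cyclic orders obtained in this way are independent and uniform, and they are independent of the tree. Thus $X^N$ is a rotor walk with i.i.d.\ cyclic orders, started from a uniform spanning tree. Once this environment is given, the walk is deterministic. Theorem \ref{thm:main} says that it is diffusive in every dimension $d\ge3$.

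We also obtain some information on the excursions considered by Aldous and Yu \cite{AY}.

\begin{corollary}
Let $d\ge3$. If $\omega_N\to\infty$ and $n_N=o(N^2)$, then the probability that the uniform Eulerian circuit returns to its starting vertex at some time in $[\omega_N,n_N]$ tends to $0$.
\end{corollary}

\begin{proof}
We saw in the proof of Theorem \ref{thm:main}(ii) that $X^N$ can be coupled with $X$ so that, with probability tending to one, they agree and stay within distance $o(N)$ of the origin up to time $n_N$. The path $X$ visits the origin at most $2d$ times, so its last visit is a.s.\ finite.
\end{proof}

\subsection{Other Dimensions and Longer Times}\label{sec:open}

The restriction to $d\ge3$ cannot be removed. The path visits each vertex at most $2d$ times. For $d=1$, this rules out diffusive scaling. For $d=2$, it forces every diffusive scaling limit to have an occupation measure with bounded density, whereas the occupation measure of planar Brownian motion is singular.

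Theorem \ref{thm:main} does not describe the circuit at times of order $N^2$ or more. We expect the lift of the entire circuit to converge to a Brownian bridge, but we have not proved this. Our argument also does not cover rotor walks with one fixed cyclic order at all vertices, which is the original model of \cite{PDDK}, because switching changes the cyclic order.

\end{document}
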